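\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Card}{Card}
\def\bQ{\mathbf{Q}}\def\bZ{\mathbf{Z}}\def\bR{\mathbf{R}}\def\bC{\mathbf{C}}\def\bP{\mathbf{P}}
\def\Qb{\overline{\mathbf{Q}}}
\def\fko{\mathfrak{o}}\def\fka{\mathfrak{a}}\def\fkg{\mathfrak{g}}
\def\sD{\mathscr{D}}\def\sO{\mathscr{O}}\def\sP{\mathscr{P}}\def\sB{\mathscr{B}}\def\sA{\mathscr{A}}
\def\GL{\mathrm{GL}}\def\Mat{\mathrm{M}}
\newcommand{\sumi}{\sideset{}{^*}\sum_{\iota}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
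\newtheorem*{theo*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remarque}{Remark}
\numberwithin{equation}{section}

\title{Algebraic points on holomorphic discs\\ and periods on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Theorems of Schneider-Lang type bound the algebraic points of a transcendental solution of a differential equation, provided that it has finite order of growth on a parabolic curve. We prove two such theorems on a complex or $p$-adic disc, with no growth condition. The first counts algebraic points of given degree and height. The second, for linear equations, allows values in a field of positive transcendence degree. We apply it to Hecke orbits. If an abelian variety over~$\Qb$ without complex multiplication lies on a Shimura curve attached to a totally real field of degree~$n$, then at least~$n$ of its periods are algebraically independent. In particular, there are abelian varieties with endomorphism ring~$\bZ$ and arbitrarily many algebraically independent periods. The lower bound previously available was Chudnovsky's, which is~$2$.
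\end{abstract}

\section*{Introduction}

Consider meromorphic functions of finite order on~$\bC$ which satisfy a polynomial differential system over a number field, and suppose that two of them are algebraically independent. By the Schneider-Lang theorem, only finitely many points are sent by all these functions into a given number field. D.~Bertrand~\cite{Be} let the field vary and bounded the sum of the inverses of the degrees of the algebraic points. M.~Herblot~\cite{He} extended his inequality to formal germs uniformized by an affine curve over~$\bC$ or~$\bC_p$, and C.~Gasbarri~\cite{Gas} treated parabolic Riemann surfaces.

None of these statements applies to a hyperbolic leaf, and the period maps of families of varieties are of this kind. In this article we work on a disc. The heights of the points then replace the order of growth. For a polynomial system, we show that a smaller disc contains $O(dh)$ algebraic points of degree at most~$d$ and logarithmic height at most~$h$, where $h\geqslant 1+\log d$ (Theorem~\ref{count}). For a linear system satisfying Galochkin's condition, we allow the values to be linear combinations of finitely many fixed numbers, with algebraic coefficients of degree at most~$d$. If these numbers have transcendence degree~$t$ and the functions have transcendence degree $\gamma>t$, the number of points is
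\begin{equation}\label{intro}\tag{$*$}
O\bigl(dh\,(d^2h)^{t/(\gamma-t)}\bigr)
\end{equation}
(Theorem~\ref{crit}). A large supply of points of small degree therefore forces algebraic independence.

\bigskip

Our application concerns Grothendieck's period conjecture. For an abelian variety~$A$ over~$\Qb$, it predicts that the transcendence degree of the field of periods is the dimension of the Mumford-Tate group. G.~Chudnovsky proved that this degree is at least~$2$ (see~\cite{Ch,Gr}). We know of no larger lower bound in the literature; see the introduction of~\cite{Fo} for a discussion.

A Shimura curve of Hodge type is attached to a quaternion algebra over a totally real field~$F$. The derived Lie algebra of its generic Mumford-Tate group is, over~$\Qb$, a sum of copies of~$\mathfrak{sl}_2$ indexed by the real embeddings of~$F$. Let~$A$ be the fibre at an algebraic point, and~$\Sigma$ a set of such embeddings. The corresponding copies of~$\mathfrak{sl}_2$ act on the homology of~$A$. Their matrices in an algebraic de~Rham basis generate a subfield~$\sP_\Sigma(A)$ of the field of periods. Our main result is the following (Theorem~\ref{main}).

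\begin{theo*}
Let~$A$ be the abelian variety above an algebraic point of a Shimura curve of Hodge type, attached to a totally real field~$F$ of degree~$n$. Assume that~$A$ does not have complex multiplication. Then, for every set~$\Sigma$ of real embeddings of~$F$,
\[\trdeg_{\bQ}\sP_\Sigma(A)\geqslant\Card\Sigma.\]
In particular, at least~$n$ periods of~$A$ are algebraically independent.
\end{theo*}

The conjecture predicts the value $3\Card\Sigma$, so we obtain one third of it. The theorem gives three algebraically independent periods for every non-CM abelian fourfold in Mumford's families~\cite{Mu}. It does so too for the Jacobian of $y^7=x(x-1)(x-\lambda)$, for every algebraic $\lambda\neq0,1$ for which this Jacobian is not CM, since these Jacobians lie on a Shimura curve with $F=\bQ(\cos\frac{2\pi}{7})$ (see~\cite{dJN}). It also shows that the transcendence degree is unbounded among abelian varieties with endomorphism ring~$\bZ$ (Corollary~\ref{mumford}).

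Y.~Andr\'e~\cite{An2} gave a proof of Chudnovsky's theorem for elliptic curves by means of $G$-functions. Recently G.~Baldi, G.~Binyamini and D.~Urbanik~\cite{BBU} used $G$-functions to find, for each~$\delta$, many algebraic fibres of a family whose periods have no unexpected relation of degree at most~$\delta$. There the fibres depend on~$\delta$, whereas algebraic independence requires all degrees at one fibre. As for Theorem~\ref{count}, it may be compared with the polylogarithmic bounds of~\cite{Bi}. These count a larger set, since only two coordinates are required to be rational; our bound is linear in~$h$ because the whole jet is algebraic.

\bigskip

Here is the idea of the proof. A Shimura curve has dimension one, yet its adjoint periods form $3n$ algebraically independent functions. Up to factors~$M^\varepsilon$, the Hecke orbit of~$A$ provides~$M^2$ points in a fixed disc, with degree at most~$M$ and height $O(\log M)$. At each of them, the values of these functions are linear combinations of the adjoint periods of~$A$. Comparing with~\eqref{intro} gives $1+2t/(\gamma-t)\geqslant2$, that is, $t\geqslant\gamma/3$.

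The proof of Theorem~\ref{count} uses the slopes method of J.-B.~Bost~\cite{Bo}, with Herblot's treatment of conjugate points. The proof of Theorem~\ref{crit} combines several known devices:
\begin{itemize}
\item Gelfond's auxiliary functions with transcendental coefficients;
\item Laurent's interpolation determinants~\cite{La};
\item Shidlovsky's Wronskian argument at several points, as in~\cite{BB};
\item a reduction to a semistable object, in the spirit of~\cite{FW}.
\end{itemize}
Isogenous curves were already used as evaluation points in the proof of the Mahler-Manin conjecture~\cite{BDGP}.

Section~\ref{s1} contains the analytic estimates and Theorem~\ref{count}. Section~\ref{s2} proves Theorem~\ref{crit}. Section~\ref{s3} estimates the number, the degrees and the heights of the points in a Hecke orbit, and Section~\ref{s4} deduces the main theorem.

\bigskip

We end with some notation. Fix a place~$v$ of~$\bQ$ and an inclusion $\Qb\subset\bC_v$, where $\bC_\infty=\bC$. The letter~$k$ denotes a number field in~$\Qb$, and~$\fko_k$ its ring of integers. An \emph{embedding} of a number field~$K$ is a homomorphism $\iota:K\to\bC_p$ for some $p\leqslant\infty$. We write $\sum^*_\iota$ for the sum over all embeddings, divided by $[K:\bQ]$. Thus
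\[\sumi\log|\iota a|=0\quad(a\in K^\times),\qquad h(a_1,\dots,a_r)=\sumi\log\max(1,|\iota a_1|,\dots,|\iota a_r|).\]
We fix closed concentric discs $\Delta'\subset\Delta$ in~$\bC_v$, with radii $R'<R$ in $|\bC_v^\times|$. A function is \emph{holomorphic on~$\Delta$} if it is holomorphic in a neighbourhood of~$\Delta$ ($v=\infty$) or rigid analytic on~$\Delta$ ($v<\infty$). Its supremum norm is~$\|f\|$. The letter~$C$ denotes positive constants which depend only on the data fixed in the statement, and may change from line to line.

\section{Algebraic points on a disc}\label{s1}

\subsection{Analytic estimates}

Let $a_\nu(f)$ be the Taylor coefficients of~$f$ at the centre of~$\Delta$, in an affine coordinate~$z$ for which~$\Delta$ is the unit disc. They satisfy $|a_\nu(f)|\leqslant\|f\|$.

\begin{lemme}\label{schwarz}
There exist $C>0$ and $\kappa\in\mathopen]0,1\mathclose[$, depending only on the two discs, with the following properties. Let $\xi\in\Delta'$ and $j\geqslant0$.
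\begin{enumerate}
\item If~$f$ is holomorphic on~$\Delta$ and vanishes to order at least~$j$ at~$N$ distinct points of~$\Delta'$, then $|f^{(j)}(\xi)/j!|\leqslant C^j\kappa^{Nj}\|f\|$.
\item There are numbers $u_\nu$ with $|u_\nu|\leqslant C^j\kappa^\nu$ such that $f^{(j)}(\xi)/j!=\sum_\nu u_\nu a_\nu(f)$ for every~$f$ holomorphic on~$\Delta$.
\end{enumerate}
\end{lemme}

\begin{proof}
We may assume that~$\Delta$ is the unit disc. Choose $R''\in|\bC_v^\times|$ with $R'<R''<1$, and put $\kappa=(R'+R'')/(1+R'R'')$, so that $R''\leqslant\kappa<1$. For $w\in\Delta'$, the function $(z-w)/(1-\bar wz)$ if $v=\infty$, or $z-w$ if $v<\infty$, is bounded by~$\kappa$ on $|z|\leqslant R''$. Dividing by it does not change the supremum norm on~$\Delta$. In the first assertion we thus have $|f|\leqslant\kappa^{Nj}\|f\|$ on $|z|\leqslant R''$, and Cauchy's inequality concludes. The second assertion is Cauchy's inequality for~$z^\nu$ on the same disc.
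\end{proof}

\subsection{Polynomial differential systems}

We use the following multiplicity estimate of A.~Gabrielov~\cite{Gab}. Given a polynomial vector field on~$\bC^r$, there is a constant~$C$ with this property: on the trajectory through any nonsingular point, a polynomial of degree at most $D\geqslant1$ either vanishes identically or vanishes at that point to order at most~$CD^{2r}$.

\begin{theo}\label{count}
Let $y=(y_1,\dots,y_r)$ be holomorphic on~$\Delta$ and satisfy $y_i'=p_i(y)$, with $p_i\in k[Y_1,\dots,Y_r]$. Assume that $y_1$ and $y_2$ are algebraically independent over~$\bQ$. Then there is a constant~$C$ such that, for all $d\geqslant1$ and $h\geqslant1+\log d$, there are at most $Cdh$ points $\xi\in\Delta'$ for which $y(\xi)$ is algebraic, of degree at most~$d$ over~$k$ and height at most~$h$.
\end{theo}

\begin{proof}
Let~$\Xi$ be a set of $N\geqslant1$ such points. Let~$K$ be a finite Galois extension of~$k$ containing the coordinates of the $y(\xi)$, and let $Z\subset K^r$ be the set of their conjugates over~$k$. It has at most~$Nd$ elements. Put $D=\lceil4Nd\rceil$, and let~$E$ be the $K$-span of the $m=(D+1)^2$ monomials $Y_1^aY_2^b$ with $0\leqslant a,b\leqslant D$. At every embedding we declare these monomials orthonormal.

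Let $\partial=\sum p_i\,\partial/\partial Y_i$, and consider the linear forms $P\mapsto\partial^jP(Q)$ on~$E$, for $Q\in Z$. We call~$j$ the order of such a form. Let~$E^j$ be the common kernel of the forms of order less than~$j$. Since~$y$ is not constant, the points $y(\xi)$ are nonsingular, and Gabrielov's estimate gives $E^j=0$ for $j>CD^{2r}$.

For each~$j$, choose forms of order~$j$ which induce a basis of the dual of $E^j/E^{j+1}$. We obtain a basis $\ell_1,\dots,\ell_m$ of the dual of~$E$, with orders $j_1,\dots,j_m$. Its determinant~$\sD$ on the monomials is nonzero. In an orthonormal basis adapted to the filtration, the matrix of the~$\ell_i$ is block triangular. Hence, for every embedding~$\iota$,
\[|\iota\sD|\leqslant\prod_{i=1}^m\bigl\|\ell_i|_{E^{j_i}}\bigr\|_\iota.\]

The polynomial $\partial^j(Y_1^aY_2^b)$ has degree at most $C(D+j)$ and a denominator at most~$C^j$. At an Archimedean embedding, the sum of the absolute values of its coefficients is at most $(C(D+j))^j$. Since $\log(D+j_i)\leqslant C\log D$, it follows that
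\[\sumi\log\max(1,\|\ell_i\|_\iota)\leqslant C(D+j_i)(h+\log D).\]

Let~$Q$ be the point attached to~$\ell_i$. Among the embeddings of~$K$ in~$\bC_v$, a proportion at least $1/(d[k:\bQ])$ fix~$k$ and send~$Q$ to a point $y(\xi)$ with $\xi\in\Xi$. Such an embedding permutes~$Z$. So if $P\in E^{j_i}\otimes_\iota\bC_v$, the function $P(y)$ vanishes to order at least~$j_i$ on~$\Xi$. Lemma~\ref{schwarz} gives
\[\log\bigl\|\ell_i|_{E^{j_i}}\bigr\|_\iota\leqslant C(D+j_i)\log D+Nj_i\log\kappa.\]
By the product formula,
\[\frac Nd\sum_ij_i\leqslant C(h+\log D)\sum_i(D+j_i).\]
Each order occurs at most~$Nd$ times, so $\sum_ij_i\geqslant m(m-1)/(2Nd)-m\geqslant mD$. Therefore $N/d\leqslant C\bigl(h+\log(5Nd)\bigr)$. As $\log d\leqslant h$, this implies $N\leqslant Cdh$.
\end{proof}

\section{Values in a field of given transcendence degree}\label{s2}

\subsection{Statement}

Consider a system $y'=Hy$ with $H\in\Mat_r(k(x))$. Choose a nonzero $q\in\fko_k[x]$ such that~$qH$ has entries in $\fko_k[x]$. Define $H_0=1$ and $H_{j+1}=H_j'+H_jH$, so that $y^{(j)}=H_jy$ for every solution~$y$.

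\begin{definition}
Let~$\delta_T$ be the least positive integer such that the matrices $\delta_Tq^jH_j/j!$, for $j\leqslant T$, have entries in $\fko_k[x]$. The system satisfies \emph{Galochkin's condition} if $\delta_T\leqslant C^T$ for all $T\geqslant0$.
\end{definition}

Fix a solution $y=(y_1,\dots,y_r)$ holomorphic on~$\Delta$, and assume that~$q$ has no zero in~$\Delta$. Fix also a finite subset~$\Theta$ of~$\bC_v$.

\begin{definition}
A point $\xi\in\Delta'$ is \emph{$\Theta$-admissible of degree at most~$d$} if there is an extension $k_\xi\subset\Qb$ of~$k$, of degree at most~$d$, which contains~$\xi$ and is such that every $y_i(\xi)$ is a $k_\xi$-linear combination of elements of~$\Theta$.
\end{definition}

No bound is imposed on the heights of the coefficients of these combinations.

\begin{theo}\label{crit}
Assume that the system satisfies Galochkin's condition. Put
\[\gamma=\trdeg_{\bC_v(x)}\bC_v(x,y_1,\dots,y_r),\qquad t=\trdeg_kk(\Theta),\]
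and assume $t<\gamma$. Then there is a constant~$C$ such that, for all $d\geqslant1$ and $h\geqslant1+\log d$, the number of $\Theta$-admissible points~$\xi$ of degree at most~$d$ with $h(\xi)\leqslant h$ is at most
\[C\,dh\,(d^2h)^{t/(\gamma-t)}.\]
\end{theo}

For the proof, we fix a set~$\Xi$ of $N\geqslant1$ such points and an integer $L\geqslant1$. \emph{The constants~$C$ do not depend on $\Xi$, $d$, $h$ or~$L$.} An integer~$T$ will tend to infinity with everything else fixed. The symbols $O$ and~$o$ refer to this limit and may depend on $\Xi$ and~$L$, as may the constants $c_0$ and~$c_1$ below.

\subsection{Evaluation morphisms}

We may assume $1\in\Theta$. Let~$R_L$ be the $k$-span of the products of~$L$ elements of~$\Theta$. For large~$L$ its dimension is a polynomial in~$L$ of degree~$t$, so
\[C^{-1}L^t\leqslant\dim_kR_L\leqslant CL^t\qquad(L\geqslant1).\]
Let~$\Lambda_0$ be the $k[x]$-module of functions on~$\Delta$ generated by the $\theta y^\alpha$, where $\theta\in R_L$ and $|\alpha|\leqslant L$. It is finitely generated and torsion free, hence free. It is stable under $\partial=q\,d/dx$.

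Choose~$\gamma$ of the~$y_i$ which are algebraically independent over $\bC_v(x)$. The products of their monomials with the elements of a $k$-basis of~$R_L$ are linearly independent over $k(x)$. Hence
\begin{equation}\label{rank}
\rk\Lambda_0\geqslant C^{-1}L^{t+\gamma}.
\end{equation}

Let $\xi\in\Xi$. Since $y^{(j)}(\xi)=H_j(\xi)y(\xi)$, the Taylor coefficients at~$\xi$ of every $f\in\Lambda_0$ lie in the $k_\xi$-span of~$R_{2L}$. Choose a $k_\xi$-basis $(\omega_{\xi,i})_i$ of this span. It has at most~$CL^t$ elements, and the Taylor series of~$f$ at~$\xi$ can be written uniquely as
\begin{equation}\label{taylor}
f=\sum_i\omega_{\xi,i}\,\lambda_{\xi,i}(f),\qquad\lambda_{\xi,i}(f)\in k_\xi[[x-\xi]].
\end{equation}
The maps~$\lambda_{\xi,i}$ are $k[x]$-linear and commute with~$\partial$.

Let $K\subset\Qb$ be a finite Galois extension of~$k$ containing all the~$k_\xi$. For $\sigma\in\Gal(K/k)$, applying~$\sigma$ to the coefficients gives a map $\sigma\lambda_{\xi,i}:\Lambda_0\to K[[x-\sigma\xi]]$ with the same two properties. For $\eta\in K$, let~$W_\eta$ be the $K$-span of all the maps $\sigma\lambda_{\xi,i}$ with $\sigma\xi=\eta$. We have $\sigma W_\eta=W_{\sigma\eta}$. Only conjugates~$\eta$ of points of~$\Xi$ occur, and they satisfy $q(\eta)\neq0$ and $h(\eta)\leqslant h$.

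A submodule~$\Lambda$ of~$\Lambda_0$ will be called \emph{differential} if it is stable under~$\partial$ and $\Lambda_0/\Lambda$ is torsion free. We write $W_\eta|_\Lambda$ for the space of restrictions to~$\Lambda$ of the elements of~$W_\eta$, and we put
\[w(\Lambda)=\sum_\eta\dim_KW_\eta|_\Lambda.\]
Each $\lambda_{\xi,i}$ has at most~$d$ conjugates, so
\begin{equation}\label{w}
w(\Lambda)\leqslant w(\Lambda_0)\leqslant CNdL^t.
\end{equation}
If $\Lambda\neq0$, then $W_\xi|_\Lambda\neq0$ for every $\xi\in\Xi$, because a nonzero function has a nonzero Taylor series. Thus $w(\Lambda)\geqslant N$.

\subsection{Choice of the submodule and zero estimate}

Among the nonzero differential submodules, choose one, $\Lambda$, for which $w(\Lambda)/\rk\Lambda$ is minimal. This is possible because the ratio takes finitely many values. Put
\[m=\rk\Lambda,\qquad w=w(\Lambda),\qquad\mu=w/m.\]
By \eqref{rank} and~\eqref{w},
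\begin{equation}\label{mu}
N\leqslant w\leqslant CNdL^t,\qquad0<\mu\leqslant CNdL^{-\gamma}.
\end{equation}
Fix a basis $f_1,\dots,f_m$ of~$\Lambda$ over $k[x]$. The \emph{degree} of an element of~$\Lambda$ is the largest degree of its coordinates. The derivation~$\partial$ increases degrees by at most a constant~$c_0$.

\begin{lemme}\label{zero}
There is a constant~$c_1\geqslant0$ with the following property. Let $T\geqslant m$, and let $f\in\Lambda$ be nonzero. If $\lambda(f)$ vanishes at~$\eta$ to order at least~$T$ for every~$\eta$ and every $\lambda\in W_\eta$, then $\deg f\geqslant\mu T-c_1$.
\end{lemme}

\begin{proof}
Let~$\Lambda'$ be the saturation in~$\Lambda$ of the module generated by the~$\partial^if$, and let~$m'$ be its rank. It is a differential submodule, and $f,\partial f,\dots,\partial^{m'-1}f$ are linearly independent. Let~$Q$ be the matrix whose columns are their coordinates in a basis $e_1,\dots,e_{m'}$ of~$\Lambda'$. Then
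\[f\wedge\partial f\wedge\dots\wedge\partial^{m'-1}f=(\det Q)\,e_1\wedge\dots\wedge e_{m'}.\]
In the basis of $\bigwedge^{m'}\Lambda$ given by the~$f_b$, the coordinates of $e_1\wedge\dots\wedge e_{m'}$ are polynomials, not all zero. Therefore $\deg\det Q\leqslant m'\deg f+c_0m^2$.

Fix~$\eta$, and let $\lambda_1,\dots,\lambda_a$ be a basis of $W_\eta|_{\Lambda'}$. The matrix $(\lambda_i(e_j))$ has rank~$a$ at $x=\eta$. Indeed, suppose that all the values on~$\Lambda'$ of a combination~$\lambda$ of the~$\lambda_i$ have zero constant term. Since~$\Lambda'$ is stable under~$\partial$ and $q(\eta)\neq0$, successive differentiation shows that $\lambda=0$ on~$\Lambda'$.

We can therefore complete this matrix, by constant rows, to a matrix $U\in\GL_{m'}(K[[x-\eta]])$. The entries of the first~$a$ rows of~$UQ$ are the series $\partial^j\lambda_i(f)$ with $j<m'$, and they vanish to order at least $T-m$. So $\det Q$ vanishes at~$\eta$ to order at least $a(T-m)$. Summing over~$\eta$ gives
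\[w(\Lambda')(T-m)\leqslant m'\deg f+c_0m^2.\]
By the choice of~$\Lambda$, we have $w(\Lambda')\geqslant\mu m'$. The lemma follows with $c_1=\mu m+c_0m^2$.
\end{proof}

For large~$T$, let~$D$ be the largest integer smaller than $\mu T-c_1$. Fix a basis of each $W_\eta|_\Lambda$, and form the following matrix with entries in~$K$.
\begin{itemize}
\item Its columns are indexed by the functions $x^af_b$, with $0\leqslant a\leqslant D$ and $1\leqslant b\leqslant m$. There are at least $wT-mc_1$ of them.
\item Its $wT$ rows are indexed by the triples $(\eta,\lambda,j)$, where~$\lambda$ belongs to the chosen basis of $W_\eta|_\Lambda$ and $0\leqslant j<T$.
\item The entry is the coefficient of $(x-\eta)^j$ in $\lambda(x^af_b)$.
\end{itemize}
The kernel of this matrix is stable under $\Gal(K/k)$, since $\sigma W_\eta=W_{\sigma\eta}$. It is thus spanned by vectors defined over~$k$, and Lemma~\ref{zero} shows that it is zero. Hence there is a nonzero minor $\sD\in K$ which uses all the columns and omits at most~$mc_1$ rows.

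\subsection{Estimation of the determinant}

\begin{lemme}\label{arith}
There are numbers $b_\iota(\eta)\geqslant0$ such that every entry~$u$ of a row attached to~$\eta$ satisfies $\log|\iota u|\leqslant b_\iota(\eta)$, and
\[\sumi b_\iota(\eta)\leqslant C\bigl((T+D)h+T\log L\bigr)+o(T).\]
\end{lemme}

\begin{proof}
Let $Y_\eta=\sum_jH_j(\eta)(x-\eta)^j/j!$ be the fundamental matrix at~$\eta$. For $\lambda\in W_\eta$ and $\theta\in R_L$, the family $(\lambda(\theta y^\alpha))_{|\alpha|\leqslant L}$ is a formal solution of the direct sum of the symmetric powers of order at most~$L$ of the system. A fundamental matrix of this sum is given by the symmetric powers of~$Y_\eta$. Hence each $\lambda(f_b)$ is a $K[x]$-linear combination of products of at most~$L$ entries of~$Y_\eta$. This combination does not depend on~$T$, so its coefficients contribute only $O(1)$.

The matrices $P_j=q^jH_j$ satisfy $P_{j+1}=qP_j'-jq'P_j+P_j\,qH$. Thus~$P_j$ has degree at most~$Cj$, and the Archimedean absolute values of the coefficients of $P_j/j!$ are at most~$C^j$. Put
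\[B_\iota=C_\iota\max(1,|\iota\eta|)^C\max(1,|\iota q(\eta)|^{-1}),\]
where $C_\iota=1$ if~$\iota$ is ultrametric and~$C_\iota$ is a large constant otherwise. The entries of $\iota H_j(\eta)/j!$ are bounded by $B_\iota^j$ in the Archimedean case, and by $B_\iota^j|\delta_j|^{-1}$ in the ultrametric case. Moreover $\sum^*_\iota\log B_\iota\leqslant Ch$.

Consider a coefficient of order at most~$T$ in a product of at most~$L$ entries of~$Y_\eta$. It is a sum of at most $(T+1)^L$ terms. In each term, arrange the orders of the factors as $j_1\geqslant j_2\geqslant\cdots$. Then $j_i\leqslant T/i$, so the product of the~$\delta_{j_i}$ divides
\[\prod_{i\leqslant L}\delta_{\lfloor T/i\rfloor}\leqslant C^{T(1+\log L)}.\]
Finally, multiplication by $x^a=(\eta+(x-\eta))^a$ costs a factor $\max(1,|\iota\eta|)^D$, and a further factor~$2^D$ in the Archimedean case. Summing over~$\iota$ gives the lemma.
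\end{proof}

Let~$\beta_\iota$ be the sum of the $b_\iota(\eta)$ over the rows of~$\sD$. Then $\log|\iota\sD|\leqslant\beta_\iota$ if~$\iota$ is ultrametric, and $\log|\iota\sD|\leqslant\beta_\iota+o(T^2)$ if it is Archimedean. Some embeddings give a better bound.

\begin{lemme}\label{small}
For every embedding $\iota:K\to\bC_v$ which is the identity on~$k$,
\[\log|\iota\sD|\leqslant\beta_\iota+CNT(T+D)+\tfrac14N^2T^2\log\kappa+o(T^2).\]
\end{lemme}

\begin{proof}
Such an embedding is an element~$\sigma$ of $\Gal(K/k)$. The number~$\sigma\sD$ is a minor of the same kind as~$\sD$, formed with the conjugate bases of the spaces $W_\eta|_\Lambda$. Let~$J$ be the set of orders $j<T$ for which no row is omitted. It has at least $T-mc_1$ elements.

Let $\xi\in\Xi$. By~\eqref{taylor}, the Taylor expansion at~$\xi$ is a $\bC_v$-linear combination of the elements of the basis of $W_\xi|_\Lambda$. It is nonzero on~$\Lambda$, so one of the coefficients is nonzero, and this coefficient does not depend on~$T$. For each $j\in J$, a row operation therefore replaces one of the rows $(\xi,\lambda,j)$ by the row
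\[\bigl((x^af_b)^{(j)}(\xi)/j!\bigr)_{a,b}.\]
Together these operations multiply the absolute value of the determinant by~$e^{O(T)}$. They produce $N'=N\Card J=NT+O(1)$ new rows.

By Lemma~\ref{schwarz}, each new row has the form $\sum_\nu u_\nu\mathbf a_\nu$, where $|u_\nu|\leqslant C^T\kappa^\nu$ and $\mathbf a_\nu=(a_\nu(x^af_b))_{a,b}$. The entries of~$\mathbf a_\nu$ are $O(C^D)$, uniformly in~$\nu$. Expand the determinant by multilinearity. Only the families of pairwise distinct indices $\nu_1,\dots,\nu_{N'}$ contribute. For these families $\sum_i\nu_i\geqslant N'(N'-1)/2$, so
\[\sum\kappa^{\nu_1+\dots+\nu_{N'}}\leqslant\kappa^{N'(N'-1)/4}(1-\sqrt\kappa)^{-N'}.\]
The remaining rows are bounded by Lemma~\ref{arith}. Each determinant in the expansion has at most $(wT)!=e^{o(T^2)}$ terms. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
The embeddings in Lemma~\ref{small} form a proportion $1/[k:\bQ]$ of the embeddings of~$K$ in~$\bC_v$. Apply the product formula to~$\sD$, which has at most~$wT$ rows. Using $N\leqslant w$ and $D\leqslant\mu T$, we get
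\[N^2T^2\leqslant CwT^2\bigl((1+\mu)h+\log L\bigr)+o(T^2).\]
Divide by~$T^2$ and let~$T$ tend to infinity. By~\eqref{mu}, there is a constant~$C_0$, independent of $\Xi$, $d$, $h$ and~$L$, such that
\[N\leqslant C_0\,dL^t(h+\log L)+C_0\,Nd^2h\,L^{t-\gamma}.\]
Take for~$L$ the least positive integer such that $L^{\gamma-t}\geqslant2C_0d^2h$. The last term is then at most~$N/2$. Since $h\geqslant1+\log d$, we also have $\log L\leqslant Ch$. Hence $N\leqslant Cdh(d^2h)^{t/(\gamma-t)}$.
\end{proof}

\section{Hecke orbits on Shimura curves}\label{s3}

From now on $v=\infty$.

\subsection{Shimura curves of Hodge type}\label{shimura}

We recall the standard setting; see~\cite{Mo} for the classification of these curves. Let $(V,\psi)$ be a symplectic $\bQ$-vector space. Let $(G,X)$ be a Shimura subdatum of the Siegel datum of $(V,\psi)$, where~$X$ has dimension one and~$G$ is the generic Mumford-Tate group. The adjoint group~$G^{\rm ad}$ is $B^\times/F^\times$, viewed as a group over~$\bQ$. Here~$F$ is a totally real field, of degree~$n$ say, and~$B$ is a quaternion algebra over~$F$ which is split at exactly one real place.

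Fix a component~$X^+$ of~$X$ and a lattice $V_\bZ\subset V$ on which~$\psi$ is integral. Each point of~$X^+$ is a complex structure on~$V_\bR$, and makes $V_\bR/V_\bZ$ a polarized abelian variety. Let $\Gamma\subset G(\bQ)$ be a neat congruence subgroup which preserves $X^+$ and~$V_\bZ$. The \emph{Shimura curve} $S=\Gamma\backslash X^+$ carries a polarized abelian scheme~$\sA$. Both are defined over a number field~$k$. The map from~$S$ to the coarse moduli space of polarized abelian varieties has finite fibres, of bounded cardinality. By Borel's density theorem, the image of~$\Gamma$ is Zariski dense in~$G^{\rm ad}$.

Fix $s\in S(\Qb)$, a point $o\in X^+$ above~$s$, and put $A=\sA_s$. We assume that~$A$ does not have complex multiplication, that is, its Mumford-Tate group is not a torus. After enlarging~$k$, we may assume that:
\begin{itemize}
\item $k$ contains the conjugates of~$F$;
\item the point~$s$ and all the endomorphisms of~$A$ are defined over~$k$;
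\item for every prime~$\ell$, the group $\Gal(\Qb/k)$ acts on the Tate module $V_\ell=V_\bZ\otimes\bZ_\ell$ of~$A$ through $G(\bQ_\ell)$.
\end{itemize}
The last point follows from Deligne's theorem that Hodge classes on abelian varieties are absolute Hodge~\cite{De}.

\subsection{Isogenies}

The group~$B^1$ of elements of reduced norm one is the simply connected cover of the derived group of~$G$, and so acts on~$V$. Over~$\Qb$ it is a product of copies of~$\mathrm{SL}_2$, indexed by the real embeddings~$\tau$ of~$F$. Its irreducible representations are the $\bigotimes_\tau\Sym^{a_\tau}$.

We extend the action to $B\otimes\Qb=\prod_\tau\Mat_2(\Qb)$ by the same formulas. Thus a central element $(z_\tau)$ acts by $\prod z_\tau^{a_\tau}$ on the isotypic component of type~$(a_\tau)$. This description is Galois equivariant. We obtain a multiplicative polynomial map
\[\rho:B\longrightarrow\End V\]
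defined over~$\bQ$, with $\rho(1)=1$.

The isotypic components are stable under the connected group~$G$. They are also pairwise orthogonal for~$\psi$, since the representations of~$B^1$ are self-dual. Writing $b\in B^\times$ over~$\Qb$ as a central element times an element of~$B^1$, we get the following facts.
\begin{enumerate}
\item Conjugation by~$\rho(b)$ acts on~$G$ as the class of~$b$ in~$G^{\rm ad}$ does.
\item If $g\in G$ has image~$\bar g$ in~$G^{\rm ad}$, then $g\rho(b)g^{-1}=\rho(\bar gb\bar g^{-1})$.
\item The map $\rho(\Nrd b)$ commutes with~$G$, and $\psi(\rho(b)u,\rho(b)u')=\psi(\rho(\Nrd b)u,u')$.
\end{enumerate}

Let~$\sO$ be a maximal order of~$B$, and write $\sO_\ell=\sO\otimes\bZ_\ell$. We can choose a positive integer~$e$ such that the following conditions hold.
\begin{enumerate}
\item[4.] For $b\in1+e\sO$, we have $\rho(b)\in\End V_\bZ$, and $\rho(b)\equiv1$ modulo every prime factor of~$e$.
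\item[5.] For $\ell\nmid e$, we have $\sO_\ell\simeq\Mat_2(\fko_F\otimes\bZ_\ell)$ and $\rho(\sO_\ell)\subset\End V_\ell$. Moreover, the stabilizer of~$V_\ell$ in $G(\bQ_\ell)$ normalizes~$\sO_\ell$.
\end{enumerate}
Only the last assertion needs a comment. The Lie algebra of~$B^1$ consists of the elements of~$B$ of reduced trace zero. It contains two lattices, its intersections with $\End V_\bZ$ and with~$\sO$, and they agree at almost every~$\ell$. The stabilizer of~$V_\ell$ preserves the first. For almost every~$\ell$, the second generates~$\sO_\ell$ as an algebra over $\fko_F\otimes\bZ_\ell$.

Let $b\in1+e\sO$ have totally positive reduced norm. Its class acts on~$X^+$, and by Fact~1 the complex structure $b\cdot o$ is $\rho(b)\,o\,\rho(b)^{-1}$. Let~$s_b$ be the image of $b\cdot o$ in~$S$. Then~$\rho(b)$ induces an isogeny
\[\phi_b:A\longrightarrow\sA_{s_b}.\]
It follows that $s_b\in S(\Qb)$. Let~$k_b$ be the field of definition over~$k$ of the pair $(s_b,\phi_b)$.

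\subsection{Number, degrees and heights of the points}

Fix a nonempty open subset~$\Omega$ of~$X^+$ and a nonconstant function $x\in k(S)$. The elements of $B\otimes\bR$ with totally positive reduced norm act transitively on~$X^+$. Choose a small closed ball~$U$ of such elements, with nonempty interior, such that $U\cdot o\subset\Omega$. For large~$M$, put
\[\sB(M)=(1+e\sO)\cap M^{1/2n}U.\]
Since~$\sO$ has rank~$4n$, we have $\Card\sB(M)\geqslant C^{-1}M^2$. For $b\in\sB(M)$, we have $b\cdot o\in\Omega$ and $N_{F/\bQ}(\Nrd b)\leqslant CM$.

\begin{prop}\label{hecke}
Let $\varepsilon>0$. There is a constant~$C$ such that, for large~$M$:
\begin{enumerate}
\item the points $b\cdot o$, for $b\in\sB(M)$, take at least $C^{-1}M^2$ distinct values;
\item $[k_b:k]\leqslant CM^{1+\varepsilon}$ for all $b\in\sB(M)$;
\item $h(x(s_b))\leqslant C\log M$ for all $b\in\sB(M)$ such that~$x$ is regular at~$s_b$.
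\end{enumerate}
\end{prop}

\begin{proof}
\emph{Number of points.} Suppose that $b\cdot o=b'\cdot o$ and that $c=b^{-1}b'$ is not in~$F$. Then~$c$ is elliptic at the split real place, and the identity component of its centralizer in~$G^{\rm ad}$ is the torus $F(c)^\times/F^\times$. The Mumford-Tate group of~$A$ maps into this torus. Being reductive, it is itself a torus, contrary to our assumption. Hence $b'\in F^\times b$.

A fractional ideal~$\fka$ of~$F$ has at most $CR^n/N\fka$ nonzero elements whose conjugates are all bounded by~$R$. Indeed, its points are $(N\fka)^{1/n}$-separated for the supremum norm, and there is no such element unless $R^n\geqslant N\fka$.

Choose a basis of~$B$ over~$F$ in which~$\sO$ has integral coordinates. Let $\fka(b)$ be the ideal generated by the four coordinates of~$b$. If $b$ and $zb$ both lie in $\sB(M)$, with $z\in F^\times$, then $z\in\fka(b)^{-1}$ and~$z$ has bounded conjugates. For given~$b$ there are thus at most $CN\fka(b)$ choices for~$z$. On the other hand, the number of $b\in\sB(M)$ with $\fka(b)=\fka$ is at most $C(M^{1/2}/N\fka)^4$. So the number of pairs $(b,b')$ with $b\cdot o=b'\cdot o$ is at most
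\[CM^2\sum_{\fka\subset\fko_F}(N\fka)^{-3}\leqslant CM^2.\]
The first assertion follows from the Cauchy-Schwarz inequality.

\emph{Degrees.} We first count the conjugates of $\ker\phi_b$. Its $\ell$-part is $\rho(b)^{-1}V_\ell/V_\ell$, which is trivial if $\ell\mid e$. Let $\ell\nmid e$, and let an element of $\Gal(\Qb/k)$ act on~$V_\ell$ by $g\in G(\bQ_\ell)$. By Fact~2,
\[g\rho(b)^{-1}V_\ell=\rho(b')^{-1}V_\ell,\qquad\text{where }b'=\bar gb\bar g^{-1}.\]
By Condition~5, the element~$b'$ lies in~$\sO_\ell$, and this lattice depends only on the left ideal~$\sO_\ell b'$. Furthermore $\Nrd b'=\Nrd b$.

At a prime~$\mathfrak p$ of~$F$, the ring $\Mat_2(\fko_{F,\mathfrak p})$ has $1+N\mathfrak p+\dots+(N\mathfrak p)^a$ left ideals of reduced norm~$\mathfrak p^a$. By the divisor bound, the number of conjugates of $\ker\phi_b$ is therefore at most
\[\sum_{\fka\mid\Nrd b}N\fka\leqslant CM^{1+\varepsilon}.\]

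By Fact~3, the pull-back by~$\phi_b$ of the polarization of $\sA_{s_b}$ is the polarization of~$A$ composed with $\rho(\Nrd b)$. The latter is an element of $\End A\otimes\bQ$, so it is defined over~$k$. All the conjugates $(s',\phi')$ of $(s_b,\phi_b)$ thus give the same pull-back. Consequently, two conjugates with the same kernel differ by an isomorphism of polarized abelian varieties. For a given kernel, there are then boundedly many choices for~$s'$. There are also boundedly many choices for the isomorphism, since finite subgroups of $\GL(V_\bZ)$ have bounded order. This proves the second assertion.

\emph{Heights.} The degree of~$\phi_b$ is $|\det\rho(b)|\leqslant M^C$. By Faltings's isogeny inequality~\cite{Fa}, the stable Faltings heights satisfy
\[h_{\rm Fal}(\sA_{s_b})\leqslant h_{\rm Fal}(A)+\tfrac12\log\deg\phi_b\leqslant C\log M.\]
It remains to recall that $h(x(s'))\leqslant C\max(1,h_{\rm Fal}(\sA_{s'}))$ for every $s'\in S(\Qb)$ where~$x$ is regular. Indeed, after a finite covering of~$S$ and a fixed isogeny, the family is principally polarized and has a theta structure. Its theta constants define a nonconstant map from a curve to a projective space. Up to a constant factor and a bounded term, the height for this map dominates $h\circ x$. It is in turn at most $C\max(1,h_{\rm Fal})$, by~\cite{Pa}.
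\end{proof}

\section{Proof of the main theorem}\label{s4}

\subsection{Statement}

We keep the notation of Paragraph~\ref{shimura}. Let $\fkg\subset\End V$ be the Lie algebra of the derived group of~$G$. Since~$k$ contains the conjugates of~$F$, we have $\fkg\otimes k=\bigoplus_\tau\fkg_\tau$, where each~$\fkg_\tau$ is an ideal and a form of~$\mathfrak{sl}_2$. For a set~$\Sigma$ of real embeddings of~$F$, put $\fkg_\Sigma=\bigoplus_{\tau\in\Sigma}\fkg_\tau$.

Let $H_1^{\rm dR}(A)$ be the dual of $H^1_{\rm dR}(A/k)$. Let~$\Pi_0$ be the matrix of the integration isomorphism
\[V\otimes\bC\longrightarrow H_1^{\rm dR}(A)\otimes_k\bC\]
in a basis of~$V$ and a $k$-basis of $H_1^{\rm dR}(A)$. Its entries are periods of~$A$.

\begin{definition}
The field $\sP_\Sigma(A)$ is generated over~$\Qb$ by the entries of the matrices $\Pi_0u\Pi_0^{-1}$, for $u\in\fkg_\Sigma$.
\end{definition}

\begin{theo}\label{main}
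If~$A$ does not have complex multiplication, then
\[\trdeg_\bQ\sP_\Sigma(A)\geqslant\Card\Sigma\]
for every~$\Sigma$. In particular, the periods of~$A$ generate a field of transcendence degree at least $[F:\bQ]$.
\end{theo}

\subsection{The differential system}

Choose a nonconstant function $x\in k(S)$, a basis $(\beta_i)$ of $k(S)$ over $k(x)$ containing~$1$, and a basis over $k(S)$ of the relative de~Rham homology of~$\sA$. Let~$\Pi$ be the period matrix in this basis; it is a meromorphic function on~$X^+$. Let $(u_a)$ be a $k$-basis of~$\fkg_\Sigma$, and let~$y$ be the vector formed by all the entries of the matrices
\[\beta_i\,\Pi u_a\Pi^{-1}.\]

Each $\Pi u_a\Pi^{-1}$ is the matrix of a horizontal endomorphism for the Gauss-Manin connection. Hence $dy/dx=Hy$ for a matrix~$H$ with entries in $k(x)$. This system is a sum of copies of the direct image by~$x$ of the endomorphism connection. By means of the polarization, that direct image is a direct factor of the Gauss-Manin connection in degree~$2$ of the family $\sA\times_S\sA\to S\to\bP^1$, over a dense open subset of~$\bP^1$. Andr\'e's theorem states that direct factors of Gauss-Manin connections over $k(x)$, and their direct sums, satisfy Galochkin's condition (\cite{An1}, Chapter~IV and the appendix to Chapter~V). So our system satisfies it.

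Choose a small open subset of~$X^+$ on which~$x$ is injective and holomorphic, the~$\beta_i$ are regular, the de~Rham basis remains a basis, and~$q(x)$ does not vanish. Choose the discs $\Delta'\subset\Delta$ in its image. We regard~$y$ as a holomorphic function on~$\Delta$, and we let $\Omega\subset X^+$ be the open set corresponding to the interior of~$\Delta'$.

\begin{lemme}\label{monodromy}
The transcendence degree~$\gamma$ of $\bC(x,y)$ over $\bC(x)$ is at least $3\Card\Sigma$.
\end{lemme}

\begin{proof}
The tuple $(\Pi u_a\Pi^{-1})_a$ is a point of an algebraic variety of dimension~$\gamma$ defined over $\bC(S)$. The equations of this variety remain valid after analytic continuation, which replaces the~$u_a$ by the $gu_ag^{-1}$, for $g\in\Gamma$. So its fibre at a general point of~$S$, which has dimension~$\gamma$, contains a linearly isomorphic copy of the $\Gamma$-orbit of~$(u_a)$. By Zariski density it contains a copy of the $G^{\rm ad}(\bC)$-orbit. The adjoint group of~$\fkg_\Sigma$ acts freely on the bases of~$\fkg_\Sigma$, so this orbit has dimension $3\Card\Sigma$.
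\end{proof}

Let~$\Theta$ be the set of entries of the matrices $\Pi_0u_a\Pi_0^{-1}$. Its transcendence degree~$t$ is that of $\sP_\Sigma(A)$.

\begin{lemme}\label{admissible}
For $b\in\sB(M)$, the point $\xi_b=x(s_b)$ of~$\Delta'$ is $\Theta$-admissible of degree at most $[k_b:k]$.
\end{lemme}

\begin{proof}
The isogeny~$\phi_b$ acts on singular homology by~$\rho(b)$, and on de~Rham homology by an invertible matrix~$\Phi_b$ with entries in~$k_b$. Integration is functorial, so $\Pi(b\cdot o)\,\rho(b)=\Phi_b\,\Pi_0$. Therefore
\[\Pi(b\cdot o)\,u_a\,\Pi(b\cdot o)^{-1}=\Phi_b\;\Pi_0\bigl(\rho(b)^{-1}u_a\,\rho(b)\bigr)\Pi_0^{-1}\;\Phi_b^{-1}.\]
By Fact~1, $\rho(b)^{-1}u_a\rho(b)$ lies in~$\fkg_\Sigma$, and so is a $k$-linear combination of the basis elements. The entries of the right-hand side are thus $k_b$-linear combinations of elements of~$\Theta$. Finally, $\xi_b$ and the $\beta_i(s_b)$ lie in~$k_b$.
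\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $t<\Card\Sigma$. By Lemma~\ref{monodromy} we have $3t<\gamma$, so
\[\vartheta=1+\frac{2t}{\gamma-t}<2.\]
Choose $\varepsilon>0$ such that $(1+\varepsilon)\vartheta<2$. The function~$x$ is injective on~$\Omega$. By Proposition~\ref{hecke} and Lemma~\ref{admissible}, the disc~$\Delta'$ therefore contains at least $C^{-1}M^2$ points which are $\Theta$-admissible, of degree at most $d=CM^{1+\varepsilon}$ and height at most $h=C\log M$. Enlarging the last constant, we may assume $h\geqslant1+\log d$. Theorem~\ref{crit} now gives
\[M^2\leqslant C\,M^{(1+\varepsilon)\vartheta}(\log M)^{\gamma/(\gamma-t)},\]
which is false for large~$M$. Hence $t\geqslant\Card\Sigma$.
\end{proof}

\begin{coro}\label{mumford}
For every odd integer~$n$, there are abelian varieties over~$\Qb$, of dimension~$2^{n-1}$ and with endomorphism ring~$\bZ$, which have at least~$n$ algebraically independent periods.
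\end{coro}

\begin{proof}
Take~$F$ totally real of degree~$n$, and~$B$ ramified exactly at $n-1$ real places. The corestriction of~$B$ to~$\bQ$ is split. The construction of Mumford (\cite{Mu} for $n=3$, \cite{VZ} in general) gives a Shimura curve for which $V\otimes\Qb$ is the tensor product of the~$n$ standard representations. This representation is irreducible of dimension~$2^n$. Hence the fibres with Mumford-Tate group~$G$ have endomorphism ring~$\bZ$, and are not CM. Such fibres exist over~$\Qb$, by~\cite[Th\'eor\`eme~5.2]{An3}, and Theorem~\ref{main} applies to them.
\end{proof}

\begin{remarque}
Since Theorem~\ref{main} holds for every~$\Sigma$, Rado's theorem on independent transversals allows one to choose one entry of a matrix $\Pi_0u\Pi_0^{-1}$, with $u\in\fkg_\tau$, for each~$\tau$, so that these~$n$ numbers are algebraically independent.

We do not reach the conjectured value $3\Card\Sigma$. The absence of complex multiplication entered only in counting the distinct points $b\cdot o$. A better bound seems to require a more substantial use of this hypothesis.
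\end{remarque}

\end{document}
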